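\documentclass[11pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{{\mathsf T}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{The square-lattice Ising model with independent self-dual random bonds.\\
Explicit stationary distribution, exact quenched free energy
and logarithmic irrelevance of disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
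We solve, at its self-dual point, a square-lattice Ising ferromagnet in which every bond is an independent random variable. In the isotropic case the couplings have density proportional to $(\sinh 2K)^{-1/2}$, and the quenched free energy per site is $\frac12\log2+\frac\pi4+\frac12$. On a cylinder of any circumference, the free energy and the correlation length are logarithmic derivatives of explicit Barnes integrals. These integrals normalize the stationary distribution of the random transfer matrices, which becomes elementary once a real twist is applied around the cylinder.

In the limit of infinite circumference, the sum of the lowest fraction $\eps$ of the Lyapunov exponents equals that of the pure critical model times $1+(1+o(1))/(2\log\eps^{-1})$. For this observable, and at fixed disorder of order one, this proves the logarithmic irrelevance of bond disorder predicted by Dotsenko and Dotsenko.
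\end{abstract}

\section{Introduction and summary}

Onsager \cite{Onsager} computed the free energy of the planar Ising model, and Kaufman \cite{Kaufman} reduced the computation to the spectrum of one $2N\times2N$ matrix. Kaufman's reduction survives when the bonds are random. It then leads to a product of non-commuting random matrices, and few exact results are known. McCoy and Wu \cite{McCoyWu} treated disorder that is constant along rows. Nishimori \cite{Nishimori} found the internal energy of spin glasses on a special line, and duality locates the transition for self-dual bond distributions \cite{Fisch}. To our knowledge, the critical quenched free energy has not been evaluated for any non-degenerate distribution of independent bonds.

A second question is what the disorder does at large scales. The model is the marginal case of the Harris criterion \cite{Harris}. Dotsenko and Dotsenko \cite{DD} argued that the effective disorder decays as the inverse logarithm of the scale, which leaves pure critical behaviour with universal logarithmic corrections; see also \cite{Shankar,Ludwig}. Rigorous work has established conformal invariance for disorder that vanishes with the mesh \cite{Mahfouf}, and a recent preprint obtains quenched convergence to SLE$_3$ for sufficiently weak two-valued disorder \cite{OpenAI}. Both results rely on a small parameter.

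Here we answer both questions for a family of bond distributions with no small parameter. The method comes from Fyodorov's solution of the $N$-channel white-noise Schr\"odinger operator \cite{Fyodorov}, a model whose individual Lyapunov exponents have since been found by Grabsch \cite{Grabsch}. Fyodorov's idea is to break flux conservation by absorption. The Riccati matrix then moves in a larger space, where its stationary density is explicit. A derivative of the normalization gives the sum of the Lyapunov exponents, and the absorption is removed at the end. We carry out this programme for Kaufman's matrices.

\subsection{Outline of the results}

For $0<\theta<1$ define the probability distribution
\be
\mu_\theta(\dd\phi)=\frac{2\,(\sinh\phi)^{\theta-1}}{B\big(\frac\theta2,\frac{1-\theta}2\big)}\,\dd\phi,\qquad \phi>0 .
\label{eq:mu}
\ee
Equivalently, $\tanh^2\phi$ is a beta variable with parameters $\frac\theta2$ and $\frac{1-\theta}2$. On a cylinder of $M$ rows, each a ring of $N\ge2$ spins, let
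\[
Z_{N,M}=\sum_{\sigma}\exp\sum_{i,r}\big(K_{i,r}\,\sigma_{i,r}\sigma_{i+1,r}+K'_{i,r}\,\sigma_{i,r}\sigma_{i,r+1}\big).
\]
All couplings are independent, with $2K\sim\mu_\theta$ and $2K'\sim\mu_{1-\theta}$. At $\theta=\frac12$ they are identically distributed. Put $f_N=\lim_{M\to\infty}(NM)^{-1}\log Z_{N,M}$, an almost sure limit. Since the couplings have finite mean, $f=\lim_N f_N$ is the usual quenched free energy of the plane.

\paragraph*{1. Every circumference (Secs.~\ref{sec:law}--\ref{sec:twist}).}
Let $\Lambda_k$ be the sum of the $k$ largest Lyapunov exponents of Kaufman's matrices. The fermions are taken antiperiodic if $N-k$ is even and periodic if $N-k$ is odd. Let $\xi_N^{-1}$ be the inverse correlation length, defined as the difference between the growth rates of the spin transfer matrix in the sectors even and odd under spin reversal. Set
\be
\begin{gathered}\tau_{k,N}(\theta)=\int_{\R^k}\prod_{i<l}(y_i-y_l)\sinh\pi(y_i-y_l)\prod_{i=1}^k w_\theta(y_i)^N\dd y_i,\\
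w_\theta(y)=\Big|\Gamma\Big(\frac{1+\theta}4+\frac{\ii y}2\Big)\Gamma\Big(\frac{1-\theta}4+\frac{\ii y}2\Big)\Big|^2 .
\end{gathered}
\label{eq:tau}
\ee

\begin{theorem}\label{th:finite}
For $1\le k\le N$ one has $\Lambda_k=\frac2N\,\partial_\theta\log\tau_{k,N}(\theta)$. Moreover,
\be
f_N=\frac{\Lambda_N}{2N}+\frac12\,\E\log(2\sinh2K'),\qquad
\xi_N^{-1}=\frac12(\Lambda_N-\Lambda_{N-1}).
\label{eq:fN}
\ee
\end{theorem}

\paragraph*{2. The plane (Sec.~\ref{sec:largeN}).}
The analogue of Onsager's critical value is the following.

\begin{theorem}\label{th:bulk}
The quenched free energy per site is
\be
f(\theta)=\frac{\log2}2+\frac18\int_0^\infty\frac{e^{\theta p}+e^{(1-\theta)p}}{\cosh^2(p/2)}\,\dd p .
\label{eq:f}
\ee
In particular $f(\frac12)=\frac12\log2+\frac\pi4+\frac12$.
\end{theorem}

\paragraph*{3. Large scales (Sec.~\ref{sec:log}).}
The lowest $\eps N$ non-negative exponents probe distances of order $1/\eps$.

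\begin{theorem}\label{th:log}
Let $0<\eps<1$ and $k=N-2\lceil\eps N/2\rceil$. The limit $S(\eps)=\lim_{N\to\infty}(\Lambda_N-\Lambda_k)/N$ exists, and
\be
S(\eps)=\frac\pi2\tan\Big(\frac{\pi\theta}2\Big)\,\eps^2\Big[1+\frac{1+o(1)}{2\log(1/\eps)}\Big],\qquad\eps\to0 .
\label{eq:S}
\ee
\end{theorem}

The pure critical model with $\sinh2K=\tan(\pi\theta/2)$ has the dispersion relation $\sinh(\gamma/2)=\sinh2K\,|\sin(p/2)|$. It therefore satisfies \eqref{eq:S} with the bracket replaced by $1+O(\eps^2)$. So the effect of disorder disappears at large scales, but only logarithmically, and the coefficient of the logarithm does not depend on $\theta$.

\subsection{The mechanisms behind the solution}

Kaufman's matrices conserve an indefinite quadratic form. We break this conservation law by a real twist $q>1$ around the cylinder, which plays the part of the absorption in \cite{Fyodorov}. The internal-norm matrix of that paper is replaced by one symmetric matrix $H_j$ for each bond of a row. The stationary density is
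\be
\prod_{j\ \rm even}|\det H_j|^{-(1-\theta)/2}\prod_{j\ \rm odd}|\det H_j|^{-(1+\theta)/2}
\label{eq:law}
\ee
on a domain cut out by inequalities. This is the counterpart of Fyodorov's constrained product of a Gibbs and an anti-Gibbs weight. Our disorder is not Gaussian, so a beta integral takes the place of his gradient identity.

Several other ideas are borrowed. Solvable gamma disorder is familiar from directed polymers \cite{Seppalainen,OSZ,BLD} and from dimers on the Aztec diamond \cite{DVP}. The exponential moments of \eqref{eq:mu} are ratios of gamma functions of the kind found in the spinor $R$-matrix of Shankar and Witten \cite{SW}. The $H_j$ are matrix versions of Smirnov's primitive of the squared fermion \cite{Smirnov}. Our coordinates are an indefinite form of the corners process of real symmetric matrices \cite{BG}. Their integral kernels are those of Halln\"as and Ruijsenaars \cite{HR}.

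All three theorems are proved in full from classical results, which are stated where they are used. The only heuristic passage is the comparison with the renormalization group in Sec.~\ref{sec:discussion}.

\subsection{Line of argument and layout}

Section~\ref{sec:model} proves \eqref{eq:fN}, and Sec.~\ref{sec:warm} shows the method for $k=1$. Section~\ref{sec:law} constructs the stationary distribution, Sec.~\ref{sec:norm} evaluates its normalization, and Sec.~\ref{sec:twist} removes the twist. Sections~\ref{sec:largeN} and~\ref{sec:log} analyse \eqref{eq:tau} at large $N$.

\section{Model, transfer matrices and observables}
\label{sec:model}

\subsection{One-particle matrices with a twist}

Put $n=2N$, and fix $1\le k\le N$ and $q\ge1$. Identify $\R^n$ with the sequences $(v_j)_{j\in\mathbb Z}$ that obey
\be
v_{j+n}=(-1)^{k-1}q\,v_j .
\label{eq:bc}
\ee
Let $g_j(\phi)$ act by
\[
(v_j,v_{j+1})\mapsto(v_j\cosh\phi+v_{j+1}\sinh\phi,\ v_j\sinh\phi+v_{j+1}\cosh\phi),
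\]
and in the same way on the translates of this pair by multiples of $n$. It has determinant one. One row of the lattice is represented by
\[
T=\prod_{j\ \rm even}g_j(\phi_j)\prod_{j\ \rm odd}g_j(\phi_j),\qquad\phi_1,\dots,\phi_n\ \text{independent with law }\mu_\theta .
\]
For independent copies $T_r$ let $\Lambda_k(q)=\lim_M M^{-1}\log\|{\wedge^k}(T_M\cdots T_1)\|$, and put $\Lambda_k=\Lambda_k(1)$.

All entries of $\wedge^kg_j(\phi)$ are non-negative for $\phi>0$. For $j=n$, the sign in \eqref{eq:bc} compensates for moving one index past $k-1$ others. The twist enters only through $g_n$, where it multiplies some entries by $q^{\pm1}$. Hence
\be
|\Lambda_k(q)-\Lambda_k|\le\log q .
\label{eq:cont}
\ee

\subsection{Free energy and correlation length}

Define $K^*$ by $\sinh2K^*\sinh2K'=1$. A change of variables shows that $2K^*\sim\mu_\theta$, so the model is self-dual. Apart from a factor $(2\sinh2K')^{1/2}$ for each vertical bond, the spin transfer matrix of one row is $\exp(\sum_iK_i\sigma_i^z\sigma^z_{i+1})\exp(\sum_iK_i^*\sigma_i^x)$. Let $\mathbb T$ be the product of these operators over $M$ rows, and let $\mathsf P=\prod_i\sigma_i^x$.

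The Jordan--Wigner transformation gives Majorana operators $\psi_1,\dots,\psi_n$ with
\[
\sigma_i^x=\ii\psi_{2i-1}\psi_{2i},\qquad
\sigma_i^z\sigma_{i+1}^z=\ii\psi_{2i}\psi_{2i+1}\quad(i<N),\qquad
\sigma_N^z\sigma_1^z=-\ii\mathsf P\psi_n\psi_1 .
\]
So on the sector $\mathsf P=\pm1$, the operator $\mathbb T$ coincides with the free-fermion operator $\mathbb T^\pm$ defined by $\psi_{n+1}=\mp\psi_1$. In the basis $(-\ii)^j\psi_j$, conjugation by $\exp(\ii\phi\psi_j\psi_{j+1}/2)$ is $g_j(\phi)$ with $q=1$. The sign in \eqref{eq:bc} is that of $k=N$ for $\mathbb T^+$ and that of $k=N-1$ for $\mathbb T^-$.

We use the standard property of the spin representation \cite{Kaufman}. If the one-particle product has singular values $e^{\pm\ell_i}$, with $\ell_1\ge\dots\ge\ell_N\ge0$, then the norms of the free-fermion operator on the two sectors are $\exp\frac12(\ell_1+\dots+\ell_{N-1}\pm\ell_N)$, in some order.

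In the $\sigma^x$ basis the entries of $\mathbb T$ dominate those of $\mathbb T^+$ in modulus, so $\|\mathbb T^+\|\le\|\mathbb T\|$. In the $\sigma^z$ basis $\mathbb T$ has positive entries. Its norm is therefore attained on $\mathsf P=1$, and differs from the sum of its entries by a factor of at most $2^N$. Thus $\|\mathbb T\|=\|\mathbb T^+\|$ grows at the rate $\Lambda_N/2$. This is the first formula in \eqref{eq:fN}.

For $\mathbb T^-$, the cyclic shift $\psi_j\mapsto\psi_{j+1}$ exchanges the odd and even layers, which have the same law. The shift has determinant $-1$, so it also exchanges the two sectors. They must therefore grow at the same rate, which forces $\ell_N/M\to0$. The common rate is $\Lambda_{N-1}/2$, and this is the second formula in \eqref{eq:fN}.

\section{Warm-up: a single vector}
\label{sec:warm}

This section shows the steps for $k=1$. Only Lemma~\ref{lem:beta} is used later.

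\paragraph*{Step 1: the twist and the flux.}
For $q>1$ the series $h_j=\sum_{l\le j}(-1)^lv_l^2$ converges. Since $g_j$ conserves $v_j^2-v_{j+1}^2$, it changes only $h_j$ and its translates. Consider the domain where $v_j>0$ and $(-1)^jh_j>0$ for all $j$. There $g_j(\phi)$ increases $|h_j|$. Run backwards, it leaves the domain exactly when $h_j$ vanishes.

\paragraph*{Step 2: a beta integral.}
Along such an orbit, $|h_j|$ has the form treated in the next lemma, with $b^2=h_{j-1}h_{j+1}$.

\begin{lemma}\label{lem:beta}
Let $b>0$, $D\ge-2b$ and $h(\phi)=\sinh\phi\,(2b\cosh\phi+D\sinh\phi)$. For $\phi>0$,
\[
\int_0^\phi h(\phi-\phi')^{-(1+\theta)/2}\,\mu_\theta(\dd\phi')=b^{-\theta}\,h(\phi)^{-(1-\theta)/2}.
\]
\end{lemma}

\begin{proof}
Put $\psi=\phi-\phi'$, $r=2b\coth\phi+D>0$ and $r'=2b\coth\psi+D$. Then
\[
h(\psi)=r'\sinh^2\psi,\qquad
\sinh\phi'=\frac{r'-r}{2b}\sinh\phi\sinh\psi,\qquad
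|\dd\psi|=\frac{\sinh^2\psi}{2b}\,|\dd r'| .
\]
The powers of $\sinh\psi$ cancel. Without the normalizing constant of $\mu_\theta$, the integral is
\[
(2b)^{-\theta}(\sinh\phi)^{\theta-1}\int_r^\infty(r'-r)^{\theta-1}r'^{-(1+\theta)/2}\dd r'
=(2b)^{-\theta}B\big(\theta,\tfrac{1-\theta}2\big)\,h(\phi)^{-(1-\theta)/2}.
\]
By the duplication formula, $2^{-\theta}B(\theta,\frac{1-\theta}2)=\frac12B(\frac\theta2,\frac{1-\theta}2)$.
\end{proof}

So the odd layer turns \eqref{eq:law} into the same weight with $\theta\to-\theta$, and the even layer turns it back.

\paragraph*{Step 3: the normalization.}
On the domain, $v_j^2=|h_{j-1}|+|h_j|$. In the variables $\log|h_j|$, the weight \eqref{eq:law} therefore describes a random walk with step weights $e^{\pm\theta s/4}(2\cosh\frac s2)^{-1/2}$, conditioned to travel the distance $2\log q$ in $n$ steps. By Fourier transformation its mass is proportional to $\int w_\theta(y)^Nq^{\ii y}\dd y$. At $q=1$ this is $\tau_{1,N}$.

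\section{The stationary distribution for general $(k,N)$}
\label{sec:law}

In this section and the next, $q>1$ and $Q=q^2$.

\subsection{The flux matrices}

A point of the Grassmannian of $k$-planes in $\R^n$ is represented by an $n\times k$ matrix $V$ with rows $v_1^\T,\dots,v_n^\T$. Extend the vectors $v_j\in\R^k$ by \eqref{eq:bc}, and set
\[
H_j=\sum_{l\le j}(-1)^lv_lv_l^\T,\qquad h_j=\det H_j,\qquad\text{so that }H_{j+n}=QH_j .
\]
As before, $g_j$ changes only $H_j$ and its translates. We write $\partial_j$ for the derivative along $g_j$.

Suppose $h_{j-1}\neq0$. Let $G$ be $(-1)^j$ times the $2\times2$ Gram matrix of $v_j,v_{j+1}$ with respect to $H_{j-1}^{-1}$, and let $I'=\mathrm{diag}(1,-1)$. The matrix determinant lemma shows that $h_j(g_j(\phi)V)$ is the quadratic form with matrix $h_{j-1}(I'+G)$, evaluated at $(\cosh\phi,\sinh\phi)$. It also gives $h_{j+1}=h_{j-1}\det(1+I'G)$. Hence
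\be
h_j(g_j(\phi)V)\ \text{is a quadratic form in $(\cosh\phi,\sinh\phi)$ of determinant}\ -h_{j-1}h_{j+1}.
\label{eq:disc}
\ee

Let $J=\mathrm{diag}((-1)^l)_{l=1}^n$, so that $V^\T JV=(Q-1)H_0$. When $h_0\ne0$, put
\[
X=1+VH_0^{-1}V^\T J=1+(Q-1)\Pi,
\]
where $\Pi$ is the $J$-orthogonal projection onto the $k$-plane. This identifies the planes with $h_0\neq0$ with the real diagonalizable matrices that satisfy $X^\T=JXJ$ and have eigenvalues $Q$ ($k$ times) and $1$ ($n-k$ times). The upper left $j\times j$ corner $X_{[j]}$ has determinant $h_j/h_0$. For $j<n$, $g_j$ acts on $X$ by conjugation.

\subsection{Corner polynomials and the invariant domain}

Since $X-1$ has rank $k$ and $X-Q$ has rank $n-k$, every $j\times j$ minor of $z-X$ is divisible by
\[
a_j(z)=(z-1)^{(j-k)_+}(z-Q)^{(j+k-n)_+}.
\]
Take the minors of $z-X$ on the rows $1,\dots,j$ and the following columns, and divide them by $a_j$:
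\[
p_j:\ \{1,\dots,j\},\qquad c_j:\ \{1,\dots,j-1,j+1\},\qquad e_j:\ \{2,\dots,j+1\}.
\]
Then $p_j$ is monic of degree $d_j=\min(j,k,n-j)$, with $p_0=p_n=1$. The polynomials $c_j$ and $e_j$ have smaller degree. For $1\le j<n$ put
\[
b_j=\frac{a_{j-1}a_{j+1}}{a_j^2}=(z-1)^{\delta_{j,k}}(z-Q)^{\delta_{j,n-k}},\qquad R_j=b_j\,p_{j-1}\,p_{j+1}.
\]
The polynomial $R_j$ is monic of degree $2d_j$.

Because $X^\T=JXJ$, exchanging the row and column sets of $c_j$ changes its sign. This gives the first identity below and, with the Desnanot--Jacobi identity, the second:
\be
\partial_jp_j=-2c_j,\qquad c_j^2\equiv R_j,\qquad p_{j-1}e_j\equiv c_je_{j-1}\quad(j\ge2).
\label{eq:ids}
\ee
Here $\equiv$ means congruence modulo $p_j$. The third identity is a three-term Pl\"ucker relation for the first $j$ rows of $z-X$. It involves the columns $1,j,j+1$ and the $j$th unit vector, with the columns $2,\dots,j-1$ held fixed. Note also that $\partial_jp_l=0$ for $l\ne j$.

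Let $s_j=(-1)^{j+k+1}$, so that $s_k=s_{n-k}=-1$. Define $\Omega$ as the set of planes with $h_0\ne0$ such that, for $1\le j<n$,
\begin{quote}
\emph{$p_j$ has simple real roots, all of sign $s_j$, and all residues of $c_j/p_j$ have sign $s_j$.}
\end{quote}
Whenever the roots of every $p_j$ have the stated signs, $R_j$ has an even number of roots, all of sign $-s_j$. In that case
\be
R_j(x)>0\quad\text{at every root $x$ of $p_j$}.
\label{eq:Rpos}
\ee

\begin{lemma}\label{lem:domain}
(a) $\Omega$ is a union of connected components of $\{h_1\cdots h_n\ne0\}$.

(b) On $\Omega$ one has $\partial_j\log|h_j|>0$ for all $1\le j\le n$.

(c) For $1\le j\le n$ and almost every $V$, the set $\{\phi:g_j(\phi)V\in\Omega\}$ is either empty or a half-line $(\phi_0,\infty)$ with $h_j(g_j(\phi_0)V)=0$.
\end{lemma}

\begin{proof}
(a) The set $\Omega$ is open, and no $h_j$ vanishes on it. Take a limit point of $\Omega$ at which no $h_j$ vanishes. There $p_j(0)\neq0$, so the roots of $p_j$ are still real and of sign $s_j$. By \eqref{eq:ids} and \eqref{eq:Rpos}, $c_j$ vanishes at none of them. On $\Omega$, $c_j$ has a zero between any two consecutive roots of $p_j$, so a multiple root in the limit would be a zero of $c_j$. Hence the roots stay simple and the residues stay non-zero. The limit point lies in $\Omega$.

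(b) Let $j<n$. By \eqref{eq:ids}, a root $x$ of $p_j$ moves according to
\be
\partial_jx=\frac{2c_j(x)}{p_j'(x)}=\frac{2s_j\sqrt{R_j(x)}}{|p_j'(x)|}.
\label{eq:flow}
\ee
Every $|x|$ increases, and so does $|h_j|$.

For $j=n$ we have
\[
\partial_n\log|h_n|=\partial_n\log|h_0|=2v_1^\T H_0^{-1}v_0=2(-1)^{k-1}q^{-1}X_{1n}.
\]
We claim that all residues of $e_j/p_j$ have sign $(-1)^k$, for every $j<n$. This holds for $j=1$, since $e_1=c_1$. Assume it for $j-1$, and let $x$ be a root of $p_j$. The poles of $e_{j-1}/p_{j-1}$ have sign $-s_j$, so its partial fraction expansion shows that its value at $x$ has sign $(-1)^ks_j$. By \eqref{eq:ids}, the residue of $e_j/p_j$ at $x$ is this value times the residue of $c_j/p_j$. This proves the claim.

The $(1,n)$ entry of $(z-X)^{-1}$ is $X_{1n}/[(z-1)(z-Q)]$. Since $n$ is even, Cramer's rule gives $e_{n-1}=-X_{1n}$. As $d_{n-1}=1$, this constant is the residue of $e_{n-1}/p_{n-1}$. So $X_{1n}$ has sign $(-1)^{k-1}$, as required.

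(c) The other determinants are constant along the orbit. By (a), the set in question is a union of components of $\{\phi:h_j\ne0\}$. By (b), $|h_j|$ increases strictly on each of them, so each is unbounded to the right. It remains to exclude the whole line.

Write $h_j=\alpha_+e^{2\phi}+\alpha_0+\alpha_-e^{-2\phi}$. If $|h_j|$ is positive and increasing on $\R$, then $\alpha_-=0$. The coefficients $\alpha_\pm$ are polynomials in $V$ and are exchanged by $v_{j+1}\mapsto-v_{j+1}$. If $\Omega\ne\emptyset$, part (b) shows that they do not vanish identically. So $\{\alpha_-=0\}$ is a null set.
\end{proof}

\subsection{Eigenvalue coordinates}

A \emph{pattern} is a family $x=(x^{(1)},\dots,x^{(n-1)})$ in which $x^{(j)}$ is a set of $d_j$ distinct real numbers of sign $s_j$. Taking the roots of the $p_j$ maps $\Omega$ smoothly to patterns.

\begin{lemma}\label{lem:chart}
Every pattern that avoids the values $1$ and $Q$ comes from exactly one point of $\Omega$.
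\end{lemma}

\begin{proof}
The pattern prescribes the characteristic polynomials $P_j=a_jp_j$ of the corners. It fixes $X_{[1]}$. Suppose that $X_{[j]}$ has been determined and is real and diagonalizable. Its eigenspaces are mutually $J$-orthogonal, hence non-degenerate. Let $\xi_i$ be real eigenvectors for the roots $x_i$ of $p_j$.

The next corner is specified by a column $w$ and a diagonal entry $\alpha$. The matrix $X_{[j]}-1$ is either invertible or has the same rank as $X-1$, so $w$ must lie in its range. The same holds for $X_{[j]}-Q$. Therefore $w=\sum_iw_i\xi_i$, and Schur's formula reads
\[
\frac{P_{j+1}(z)}{P_j(z)}=z-\alpha+(-1)^j\sum_i\frac{w_i^2\;\xi_i^\T J_{[j]}\xi_i}{z-x_i}.
\]
The left side has no poles other than the simple poles $x_i$. So this equation has a unique solution for $\alpha\in\R$ and the numbers $w_i^2$.

Choose any complex square roots $w_i$. By Cramer's rule, the residue of $c_j/p_j$ at $x_i$ is $-w_i(\xi_i)_j$. By the Desnanot--Jacobi identity and \eqref{eq:Rpos}, its square is positive. So $w_i$ is real, and exactly one of its two signs gives the residue the sign $s_j$.

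The eigenvectors of $X_{[j]}$ for $1$ and $Q$ are $J$-orthogonal to $w$, so they remain eigenvectors of $X_{[j+1]}$. On their $J$-orthogonal complement the characteristic polynomial is $p_{j+1}a_{j+1}/a_j$, which has simple roots. Thus $X_{[j+1]}$ is diagonalizable. At $j=n$ the induction yields a point of $\Omega$, and every choice was forced.
\end{proof}

A function $\Psi\ge0$ with $\Psi(VA)=|\det A|^{-n}\Psi(V)$ for $A\in GL_k(\R)$ defines a measure on the Grassmannian: one restricts $\Psi$ to orthonormal frames and multiplies by the uniform measure. We call $\Psi$ its density. If $\det g=1$, the image of this measure under $g$ has density $\Psi(g^{-1}V)$. With $\Delta$ the Vandermonde determinant, put
\[
\mathcal D(x)=\prod_{j=1}^{n-1}\Big[\,|\Delta(x^{(j)})|\prod_{i=1}^{d_j}\big|b_j(x_i^{(j)})\,p_{j+1}(x_i^{(j)})\big|^{-1/2}\Big].
\]

\begin{lemma}\label{lem:jac}
The pull-back of $\mathcal D(x)\dd x$ to $\Omega$ has density $\chi\,|h_0|^{-n/2}$, where $\chi\ge0$ is locally constant.
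\end{lemma}

\begin{proof}
Let $j<n$. The part of $\mathcal D$ that depends on level $j$ is $|\Delta(x^{(j)})|\prod_iR_j(x_i^{(j)})^{-1/2}$. Its product with the velocity \eqref{eq:flow} of $x_i^{(j)}$ does not depend on $x_i^{(j)}$. So the flow $g_j$ preserves $\mathcal D(x)\dd x$. It also preserves the density $|h_0|^{-n/2}$. The ratio of the two corresponding top-degree forms is therefore annihilated by $\partial_1,\dots,\partial_{n-1}$.

These vector fields come from the matrices $E_{j,j+1}+E_{j+1,j}$, which generate the Lie algebra $\mathfrak o(J)$. At a $J$-non-degenerate plane, every linear map from the plane to its $J$-orthogonal complement extends to an element of $\mathfrak o(J)$. So $\mathfrak o(J)$ spans the tangent space, and the ratio is locally constant.
\end{proof}

\subsection{Stationarity}

Extend $\chi$ by zero outside $\Omega$. For $|\theta|<1$, let $m_\theta$ be the measure with density
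\[
\Psi_\theta=\chi\prod_{j=1}^n|h_j|^{(-1+(-1)^j\theta)/2},
\]
and let $\cZ(\theta)$ be its mass.

\begin{proposition}\label{prop:law}
Let $0<\theta<1$. Averaged over the disorder, the odd layer of $T$ maps $m_\theta$ to a constant multiple of $m_{-\theta}$. The even layer maps $m_{-\theta}$ to a constant multiple of $m_\theta$.
\end{proposition}

\begin{proof}
Consider a $g_j$-orbit that meets $\Omega$ in a half-line, and measure $\phi$ from its endpoint. On the half-line $\chi$ is constant. By \eqref{eq:disc}, $|h_j|$ has the form in Lemma~\ref{lem:beta} with $b^2=h_{j-1}h_{j+1}$. Hence, by Lemma~\ref{lem:domain}(c), for almost every $V$,
\[
\int\big(\chi|h_j|^{-(1+\theta)/2}\big)(g_j(-\phi)V)\,\mu_\theta(\dd\phi)
=\big(\chi|h_j|^{-(1-\theta)/2}|h_{j-1}h_{j+1}|^{-\theta/2}\big)(V).
\]
The other factors of the density are constant along the orbit. Apply this identity to each odd $j$ in turn. Every odd exponent rises by $\theta$ and every even exponent falls by $\theta$. Since $h_0=Q^{-k}h_n$, the result is a constant times $\Psi_{-\theta}$. The even layer is treated in the same way.
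\end{proof}

\section{The normalization is a Barnes integral}
\label{sec:norm}

In this section $\propto$ hides positive constants that do not depend on $\theta$, on the spectral parameters or on the arguments of the functions.

\subsection{A chain of integral operators}

For $t\in\R^m$ and $t'\in\R^d$ write $\bar t=\sum_it_i$ and
\[
\omega(\dd t)=\prod_{i<l}\Big|2\sinh\frac{t_i-t_l}2\Big|\dd t,\qquad
\cK(t,t')=\prod_{i,l}\Big(2\cosh\frac{t_i-t'_l}2\Big)^{-1/2}.
\]
Let $\cQ_u$ (for $m=d$) and $\cQ_u^+$ (for $m=d+1$) be the operators
\[
F\mapsto\int\cK(t,t')\,e^{u(\bar t-\bar t')}F(t')\,\omega(\dd t').
\]
Define $\Phi_\emptyset=1$ and $\Phi_{u_1,\dots,u_d}=\cQ^+_{u_d}\Phi_{u_1,\dots,u_{d-1}}$.

By Lemmas~\ref{lem:chart} and~\ref{lem:jac} and the area formula, $\cZ(\theta)$ is the integral over all patterns of $\mathcal D(x)\prod_{j=1}^n|h_j/h_0|^{(-1+(-1)^j\theta)/2}$. Here $|h_j/h_0|$ is a power of $Q$ times $\prod_i|x_i^{(j)}|$.

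Substitute $x_i^{(j)}=s_j\exp t_i^{(j)}$. Adjacent levels have opposite signs, and the levels $k$ and $n-k$ are negative. So $\mathcal D$ becomes a product of factors $\omega$ and $\cK$, times exponentials. The total power of $\exp t_i^{(j)}$ in the integrand, including the Jacobian, is
\[
\frac{d_j-1}2-\frac{2d_j}4+1+\frac{-1+(-1)^j\theta}2=u_j-u_{j+1},\qquad u_j:=(-1)^j\frac\theta4 .
\]
Therefore $\cZ(\theta)\propto e^{c\theta}\int\mathsf f_1\mathsf f_2\,\dd\omega$ for a constant $c$, where the integral is over $\R^k$ and
\be
\mathsf f_1=\cQ_{u_{n-k}}\cdots\cQ_{u_{k+1}}\big[\cK(\cdot,0)\,\Phi_{u_1,\dots,u_k}\big],\qquad
\mathsf f_2=\cK(\cdot,\log Q)\,\Phi_{-u_n,\dots,-u_{n-k+1}} .
\label{eq:chain}
\ee

\subsection{Diagonalization by spherical functions}

We regard a symmetric function of $t\in\R^d$ as a function of the positive definite real matrix $Y$ with eigenvalues $e^{t_i}$. Then $\omega$ is the radial part of the invariant measure $\dd^*Y=(\det Y)^{-(d+1)/2}\dd Y$. The spherical functions are
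\be
F_\lambda(Y)=\int_{O(d)}\prod_{i=1}^d\Big(\frac{\det(OYO^\T)_{[i]}}{\det(OYO^\T)_{[i-1]}}\Big)^{\lambda_i+(2i-d-1)/4}\dd O .
\label{eq:sph}
\ee
Clearly $|F_\lambda|\le F_{\Re\lambda}$, and $F_{\lambda+u}=(\det Y)^uF_\lambda$ for scalar $u$. We use three classical facts \cite[Chs.~VII and XIV]{FK}.
\begin{itemize}
\item[(S1)] $F_\lambda(Y^{-1})=F_{-\lambda}(Y)$, and $\int F_\lambda(W^{1/2}OYO^\T W^{1/2})\dd O=F_\lambda(W)F_\lambda(Y)$.
\item[(S2)] $\int e^{-\Tr WY}F_\lambda(Y)\dd^*Y\propto\prod_i\Gamma(\lambda_i-\frac{d-1}4)\,F_{-\lambda}(W)$ when all $\Re\lambda_i>\frac{d-1}4$.
\item[(S3)] The transform $\hat g(\lambda)=\int gF_{-\ii\lambda}\,\dd\omega$, $\lambda\in\R^d$, satisfies the inversion and Plancherel formulas with a measure proportional to $\prod_{i<l}(\lambda_i-\lambda_l)\tanh\pi(\lambda_i-\lambda_l)\,\dd\lambda$.
\end{itemize}
Write $\Gamma(a\pm z)=\Gamma(a+z)\Gamma(a-z)$ and $\varphi(z)=\Gamma(\frac14\pm z)$. The next lemma belongs to the theory of the Calogero--Sutherland system \cite{HR,BCDK}. We include a proof for the case needed here.

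\begin{lemma}\label{lem:Q}
(a) $\cQ_uF_\lambda\propto\prod_i\varphi(\lambda_i-u)\,F_\lambda$ if all $|\Re(\lambda_i-u)|<\frac14$.

(b) $\Phi_\lambda\propto\prod_{i<l}\Gamma(\frac12\pm(\lambda_i-\lambda_l))\,F_\lambda$ if all $|\Re(\lambda_i-\lambda_l)|<\frac12$.

(c) If $u,\lambda\in\mathbb C^d$, all $|\Re(\lambda_i-u_l)|<\frac14$, and $s\in\R$, then
\[
\int\Phi_u\,\Phi_{-\lambda}\,\cK(\cdot,s)\,\dd\omega\propto e^{s(\bar u-\bar\lambda)}\prod_{i,l}\varphi(\lambda_i-u_l),
\qquad\bar u=\sum_lu_l,\quad\bar\lambda=\sum_i\lambda_i .
\]
\end{lemma}

\begin{proof}
For real parameters all the integrands below are positive. That case justifies the use of Fubini's theorem in the complex case.

Let $m\in\{d,d+1\}$, $a=(m-d+1)/4$ and $D=\mathrm{diag}(e^{t_i})$. Let $Y$ have eigenvalues $e^{t'_l}$. A Gaussian integral over real $m\times d$ matrices $G$ gives
\[
\cK(t,t')\propto(\det D)^{d/4}(\det Y)^{m/4}\int e^{-\Tr G^\T DG-\Tr G^\T GY}\dd G .
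\]
By (S2), the integral of $\cK(t,\cdot)F_\lambda$ against $\omega$ is proportional to
\[
(\det D)^{d/4}\prod_i\Gamma(a+\lambda_i)\int e^{-\Tr G^\T DG}F_{-\lambda-m/4}(G^\T G)\,\dd G .
\]
Put $G=D^{-1/2}OW^{1/2}$, where $O$ is an $m\times d$ isometry and $W>0$. Then $\dd G\propto(\det D)^{-d/2}(\det W)^{m/2}\dd^*W\,\dd O$. By (S1) and (S2), for $|\Re\lambda_i|<a$ we obtain a constant times
\[
\prod_i\Gamma(a\pm\lambda_i)\cdot(\det D)^{-d/4}\int F_{-\lambda-m/4}(O^\T D^{-1}O)\,\dd O .
\]
For $m=d$ the factor after the dot is $F_\lambda(D)$. For $m=d+1$, the definition \eqref{eq:sph} shows that it is $F_{(-\lambda,0)}(D^{-1})=F_{(\lambda,0)}(D)$. Shifting $\lambda$ by $u$ gives (a). It also gives $\cQ_u^+F_\lambda\propto\prod_i\Gamma(\frac12\pm(\lambda_i-u))F_{(\lambda,u)}$, and (b) follows by induction.

For (c) we use the induction known for Whittaker functions \cite{GLO}. By translation we may take $s=0$. Write $u=(u',u_d)$ and $\lambda=(\lambda',\lambda_d)$. Insert $\Phi_u=\cQ^+_{u_d}\Phi_{u'}$, and note that $\cK(t,t')\cK(t,0)=\cK(t,(t',0))$. Integrating over $t$ by (a) and (b) leaves
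\[
\prod_{i\le d}\varphi(\lambda_i-u_d)\int\Phi_{u'}(t')\,\Phi_{-\lambda}(t',0)\,\omega(\dd t').
\]
Now insert $\Phi_{-\lambda}=\cQ^+_{-\lambda_d}\Phi_{-\lambda'}$ and integrate over $t'$ in the same way. This yields $\prod_{l<d}\varphi(\lambda_d-u_l)$ times the integral (c) in dimension $d-1$.
\end{proof}

Let $\tau_{k,N}(\theta;q)$ be the integral \eqref{eq:tau} with the extra factor $\prod_iq^{\ii y_i}$. It is even in $\theta$.

\begin{proposition}\label{prop:norm}
For $|\theta|<1$ the mass $\cZ(\theta)$ is finite and positive, and $\cZ(\theta)\propto e^{c\theta}\tau_{k,N}(\theta;q)$ for a constant $c$.
\end{proposition}

\begin{proof}
Let $\lambda\in\R^k$ and $C(\lambda)=\prod_{i<l}\cosh\pi(\lambda_i-\lambda_l)$. By Lemma~\ref{lem:Q}(b), $F_{\pm\ii\lambda}\propto C(\lambda)\Phi_{\pm\ii\lambda}$. The transpose of $\cQ_u$ is $\cQ_{-u}$, and $|u_j|<\frac14$. So \eqref{eq:chain} and Lemma~\ref{lem:Q} give
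\[
\hat{\mathsf f}_1(\lambda)\propto C(\lambda)\prod_i\prod_{j\le n-k}\varphi(\ii\lambda_i-u_j),\qquad
\hat{\mathsf f}_2(-\lambda)\propto e^{c'\theta}C(\lambda)\prod_iQ^{\ii\lambda_i}\prod_{j>n-k}\varphi(\ii\lambda_i-u_j).
\]
The defining integrals converge absolutely, since $\mathsf f_1,\mathsf f_2>0$ and $|F_{\ii\lambda}|\le F_0$.

Each $\lambda_i$ appears in at least $k$ factors $\varphi$, each of which is $O(e^{-\pi|\lambda_i|})$. Also $C(\lambda)\le\prod_ie^{\pi(k-1)|\lambda_i|}$. So both transforms are square integrable for the Plancherel measure. Pairing with smooth compactly supported test functions and using the inversion formula shows that $\mathsf f_1,\mathsf f_2\in L^2(\omega)$, with these as their $L^2$ transforms.

Plancherel's formula now evaluates $\int\mathsf f_1\mathsf f_2\,\dd\omega$. Use $2\tanh x\cosh^2x=\sinh2x$ and $\prod_{j=1}^n\varphi(\ii\lambda_i-u_j)=w_\theta(2\lambda_i)^N$, and put $y=2\lambda$.
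\end{proof}

\section{Removing the twist: proof of Theorem~\ref{th:finite}}
\label{sec:twist}

The function $A=\frac12\sum_{j=1}^n(-1)^j\log|h_j|$ depends only on the $k$-plane, and $m_\theta=e^{\theta A}m_0$. By Proposition~\ref{prop:norm}, $A$ is integrable under $m_\theta/\cZ(\theta)$, with mean $c+\partial_\theta\log\tau_{k,N}(\theta;q)$.

Let $V$ have this law, independently of the disorder. Let $V'$ be its image under the odd layer, and let $V''=TV$. By Proposition~\ref{prop:law}, their laws are the normalized $m_{-\theta}$ and $m_\theta$. From $V$ to $V''$, the sum $\sum_{j=1}^n\log|h_j|$ increases by
\[
2\big[A(V)-A(V')\big]+2\big[A(V'')-A(V')\big].
\]
The mean of this increment is $8\,\partial_\theta\log\tau_{k,N}(\theta;q)$.

On the other hand, $\sum_j\log|h_j|-n\log\det(V^\T V)$ depends only on the plane. By stationarity, its value after $M$ rows is $o(M)$ in probability. By Oseledets' theorem, for almost every disorder the vectors in $\wedge^k\R^n$ that do not grow at the rate $\Lambda_k(q)$ form a proper linear subspace. This subspace meets the Grassmannian in a null set, and $m_\theta$ is absolutely continuous. So $\log\det(V^\T V)$ grows at the rate $2\Lambda_k(q)$ almost surely.

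Birkhoff's theorem for the stationary sequence of increments now gives
\[
2n\,\Lambda_k(q)=8\,\partial_\theta\log\tau_{k,N}(\theta;q).
\]
Let $q\to1$, using \eqref{eq:cont} and dominated convergence. Together with Sec.~\ref{sec:model}, this proves Theorem~\ref{th:finite}. \qed

\medskip
Since $\cZ$ is a Laplace transform, the same limit shows that \emph{$\log\tau_{k,N}(\theta)$ is convex on $(-1,1)$}.

\section{Large $N$: the free energy of the plane}
\label{sec:largeN}

\subsection{The gas at full filling}

The integral \eqref{eq:tau} is the partition function of a gas with pair interaction $\cL(y)=\log(y\sinh\pi y)$. Write $\langle\nu,\nu'\rangle=\iint\cL(y-y')\nu(\dd y)\nu'(\dd y')$. From now on a hat denotes the Fourier transform. Measures are assumed to have a finite first moment, and the double integrals to converge absolutely.

Combine $y\sinh\pi y=\pi y^2\prod_{m\ge1}(1+y^2/m^2)$ with
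\be
\log(1+y^2/a^2)=2\int_0^\infty e^{-ap}(1-\cos py)\,\frac{\dd p}p .
\label{eq:frullani}
\ee
Replacing the factor $y^2$ by $y^2+\delta^2$ and letting $\delta\to0$, we get
\be
\langle\nu,\nu'\rangle=-2\int_0^\infty\frac{\Re\big(\hat\nu(p)\overline{\hat\nu'(p)}\big)}{p\,(1-e^{-p})}\,\dd p .
\label{eq:fourier}
\ee
This holds when $\nu$ has total mass zero and $\nu'$ is either $\nu$ or a Schwartz density. In particular, the form is negative definite on measures of mass zero.

Consider the probability density
\[
\rho_\theta(y)=\frac{2\cos(\pi\theta/2)\cosh\pi y}{\cosh2\pi y+\cos\pi\theta},\qquad
\hat\rho_\theta(p)=\frac{\cosh(\theta p/2)}{\cosh(p/2)} .
\]
The product formula for the gamma function and \eqref{eq:frullani} give
\[
\log\frac{w_\theta(y)}{w_\theta(0)}=-2\int_0^\infty\frac{\hat\rho_\theta(p)(1-\cos py)}{p\,(1-e^{-p})}\,\dd p .
\]
By \eqref{eq:fourier} with $\nu=\delta_y-\delta_0$, the function $\cL*\rho_\theta+\log w_\theta$ is constant. Stirling's formula gives $w_\theta(y)\sim8\pi^2e^{-\pi|y|}/|y|$, which identifies the constant:
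\be
\cL*\rho_\theta+\log w_\theta=\log4\pi^2\quad\text{on }\R .
\label{eq:EL}
\ee

\subsection{Partial filling}

For $0<\eps<1$, let $\zeta$ maximize $\langle\zeta,\zeta\rangle$ among the densities with $0\le\zeta\le\rho_\theta$ and $\int\zeta=\eps$. This set is weakly compact, and the functional is continuous and strictly concave on it. So $\zeta$ exists, is unique and is even. The first-order condition says that $U=\cL*\zeta-C_0$ satisfies, for a suitable constant $C_0$,
\[
\zeta=\rho_\theta\ \text{ a.e.\ on }\{U>0\},\qquad\zeta=0\ \text{ a.e.\ on }\{U<0\}.
\]
The function $U$ is continuous and tends to $+\infty$. It cannot have a negative minimum: there $\zeta$ would vanish in a neighbourhood, and $U''=\cL''*\zeta$ would be negative, because $\cL''<0$ away from the origin. Hence
\be
U\ge0,\qquad U\cdot(\rho_\theta-\zeta)=0 .
\label{eq:obstacle}
\ee
For $\eps=0$ put $\zeta=U=0$.

\begin{proposition}\label{prop:limit}
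Let $0\le\eps<1$ and $k=N-2\lceil\eps N/2\rceil$. Then
\[
\lim_{N\to\infty}\Lambda_k/N=-2\,\langle\partial_\theta\rho_\theta,\ \rho_\theta-\zeta\rangle .
\]
\end{proposition}

\begin{proof}
Put $\kappa=1-\eps$ and $\rho=\rho_\theta-\zeta$. For positive measures $\nu$ of mass $\kappa$, let $\cE_\theta(\nu)=\frac12\langle\nu,\nu\rangle+\int\log w_\theta\,\dd\nu$. By \eqref{eq:EL} and \eqref{eq:obstacle},
\[
\cE_\theta(\nu)-\cE_\theta(\rho)=-\int U\dd\nu+\tfrac12\langle\nu-\rho,\nu-\rho\rangle .
\]
So $\rho$ is the unique maximizer of $\cE_\theta$.

We claim that $N^{-2}\log\tau_{k,N}\to\cE_\theta(\rho)$. The lower bound is Jensen's inequality for the product density $(\rho/\kappa)^{\otimes k}$, whose entropy is $O(N)$. For the upper bound, write the integrand of \eqref{eq:tau} as
\[
\exp\Big[\sum_{i<l}W(y_i,y_l)\Big]\prod_iw_\theta(y_i)^{N-(k-1)/\kappa},\qquad
W(y,y')=\cL(y-y')+\frac{\log w_\theta(y)w_\theta(y')}\kappa .
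\]
The exponent $N-(k-1)/\kappa$ is bounded and at least $1$, so the last product has integral $e^{O(N)}$. Since $w_\theta(y)\le Ce^{-\pi|y|}/(1+|y|)$, the kernel $W$ is bounded above. It extends to an upper semicontinuous kernel on $[-\infty,\infty]^2$ that equals $-\infty$ on the whole diagonal.

By the Fekete--Choquet theorem for semicontinuous kernels on a compact space \cite[Ch.~4]{BHS}, $\binom k2^{-1}\max\sum_{i<l}W(y_i,y_l)$ converges to the supremum of $\iint W\dd\nu\,\dd\nu$ over probability measures. Measures with an atom at $\pm\infty$ give $-\infty$. By truncation, it suffices to take $\nu$ compactly supported in $\R$. For such $\nu$ we have $\frac{\kappa^2}2\iint W\dd\nu\,\dd\nu=\cE_\theta(\kappa\nu)\le\cE_\theta(\rho)$. This proves the claim.

The maximizer is unique and bounded by $\rho_\theta$, so it depends weakly continuously on $\theta$. The first two $\theta$-derivatives of $\log w_\theta$ are bounded in $y$, locally uniformly in $\theta$. By the envelope theorem the limit is therefore differentiable, with derivative $\int\rho\,\partial_\theta\log w_\theta$. The functions $\log\tau_{k,N}$ are convex, so their derivatives converge as well. Finally, $\partial_\theta\log w_\theta=-\cL*\partial_\theta\rho_\theta$ by \eqref{eq:EL}.
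\end{proof}

\subsection{Proof of Theorem~\ref{th:bulk}}

Take $\eps=0$. Since $\partial_\theta\rho_\theta$ has mass zero, \eqref{eq:fourier} gives
\[
\lim_{N\to\infty}\frac{\Lambda_N}{2N}=I(\theta):=\int_0^\infty\frac{e^{p/2}\sinh\theta p}{2\sinh p\,\cosh(p/2)}\,\dd p .
\]
Differentiating the normalizing constant in \eqref{eq:mu}, and using Gauss's integral for $\Gamma'/\Gamma$, we find
\[
\E\log\sinh2K'=\int_0^\infty\frac{e^{-\theta p}-e^{-(1-\theta)p}}{1-e^{-2p}}\,\dd p=I(1-\theta)-I(\theta).
\]
By \eqref{eq:fN}, $f=\frac12\log2+\frac12[I(\theta)+I(1-\theta)]$, which is \eqref{eq:f}. At $\theta=\frac12$ the integral term equals $\frac12\int_0^\infty(\cosh x+\sinh x)\cosh^{-2}x\,\dd x=\frac\pi4+\frac12$. \qed

\paragraph*{Checks.}
Rotating the lattice by a right angle requires $f(\theta)=f(1-\theta)$. The derivation treats the two directions differently and never uses this symmetry, yet \eqref{eq:f} satisfies it. Next, as $\theta\to1$ the rows freeze and decouple, and \eqref{eq:f} indeed gives $f=\E K+o(1)$, where $\E K=\frac\pi4\tan\frac{\pi\theta}2$. Finally, for $N=1$ the matrices commute and $\Lambda_1=4\,\E K$. Barnes' first lemma gives $\tau_{1,1}\propto1/\cos\frac{\pi\theta}2$, so the formula of Theorem~\ref{th:finite} reproduces this value.

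\section{The bottom of the spectrum: proof of Theorem~\ref{th:log}}
\label{sec:log}

By Proposition~\ref{prop:limit}, the limit $S(\eps)$ exists and
\be
S(\eps)=-2\langle\partial_\theta\rho_\theta,\zeta\rangle=-4\int_0^\infty U\,\partial_\theta\rho_\theta\,\dd y .
\label{eq:SU}
\ee
Put $B=\pi^{-1}\log(1/\eps)$ and fix $0<\delta<\frac14$. Constants may depend on $\theta$ and $\delta$, and $\eps$ is small. We show that $\zeta$ is concentrated in two clouds near $\pm B$, and that $S$ is proportional to the force between them.

\paragraph*{1. A rough bound.}
Since $\zeta\le Ce^{-\pi|y|}$ has mass $\eps$, we have $\int|y|\zeta\le C\eps B$. Also $2\log|y|\le\cL(y)\le C(1+|y|)$. Therefore $-C\eps B\le\cL*\zeta(y)\le C\eps(B+|y|)$. By \eqref{eq:obstacle}, $U$ vanishes somewhere, so
\be
0\le U(y)\le C\eps(B+|y|).
\label{eq:rough}
\ee

\paragraph*{2. Recovering $\zeta$ from $U$.}
The positive kernel
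\[
\mathsf k(z)=\frac{1+3z^2}{2\pi^2z^2(1+z^2)^2}
\quad\text{satisfies}\quad
\int_\R\mathsf k(z)(1-\cos pz)\,\dd z=\frac{|p|(1-e^{-|p|})}{2\pi}.
\]
Comparison with \eqref{eq:fourier} gives, in the sense of distributions,
\be
\zeta(y)=\frac12\int_\R\mathsf k(z)\big[U(y+z)+U(y-z)-2U(y)\big]\dd z .
\label{eq:invert}
\ee
On the open set $\{U>0\}$ the density $\zeta=\rho_\theta$ is smooth. So $U$ is smooth there, and \eqref{eq:invert} holds pointwise.

\paragraph*{3. $U$ vanishes for $|y|\le(1-\delta)B$.}
Suppose that $U(y_0)>0$ at such a point, and let $y_1$ maximize $U(y)-\eps B(y-y_0)^2$ over $\R$. Then $U(y_1)>0$, and $|y_1-y_0|\le C$ by \eqref{eq:rough}. At $y_1$ the bracket in \eqref{eq:invert} is at most $2\eps Bz^2$. Since $\int z^2\mathsf k<\infty$, we get $\rho_\theta(y_1)\le C\eps B$. But $\rho_\theta(y_1)\ge c\,\eps^{1-\delta}$, which is a contradiction for small $\eps$.

\paragraph*{4. Concentration of $\zeta$.}
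We have $\mathsf k(z)\le Cz^{-4}$ for $|z|\ge1$. So \eqref{eq:rough}, \eqref{eq:invert} and Step 3 give
\be
\zeta(y)\le C\eps B^{-2}\qquad\text{for a.e.\ }|y|\le(1-2\delta)B .
\label{eq:inner}
\ee
The mass of $\zeta$ beyond $(1+\delta)B$ is $O(\eps^{1+\delta})$. The positive half-line carries mass $\eps/2$, and all but $o(\eps)$ of it lies in $[(1-2\delta)B,(1+\delta)B]$.

\paragraph*{5. The force between the clouds.}
As $y\to+\infty$ we have $\rho_\theta'<0$ and
\[
\partial_\theta\rho_\theta(y)=\tfrac12\tan(\pi\theta/2)\,\rho_\theta'(y)\,\big[1+O(e^{-2\pi y})\big].
\]
By Step 3, the error term is $O(\eps)$ on the support of $U$. Since $\cL'(y)=1/y+\pi\coth\pi y$, the derivative $U'$ is a multiple of the Hilbert transform of $\zeta$ plus a bounded function. So $U$ is locally absolutely continuous, and $U'=0$ almost everywhere on $\{U=0\}$. Hence $U'\rho_\theta=U'\zeta$. Integrating \eqref{eq:SU} by parts gives
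\[
S(\eps)=2\tan(\pi\theta/2)\,[1+O(\eps)]\int_0^\infty U'\zeta\,\dd y .
\]
Because $\cL'$ is odd, the positive half-line exerts no net force on itself. Thus
\[
\int_0^\infty U'\zeta\,\dd y=\int_0^\infty\!\!\int_0^\infty\cL'(y+y')\,\zeta(y)\zeta(y')\,\dd y\,\dd y' .
\]
Write $\cL'(z)=\pi+r(z)$ for $z>0$. Then $0<r(z)\le2/z$, and $zr(z)\to1$ as $z\to\infty$. The constant $\pi$ contributes exactly $\pi\eps^2/4$.

For the term $r$, the pairs with $y,y'\le(1-2\delta)B$ contribute $O(\eps^2B^{-3})$, by \eqref{eq:inner}. For all other pairs $r\le C/B$. By Step 4, up to an error $o(\eps^2/B)$ we may restrict both variables to $[(1-2\delta)B,(1+\delta)B]$. The contribution of $r$ therefore lies between
\[
\frac{\eps^2}{8B}\,\frac{1+o(1)}{1+\delta}\qquad\text{and}\qquad\frac{\eps^2}{8B}\,\frac{1+o(1)}{1-2\delta}.
\]
Since $\delta$ is arbitrary and $\pi B=\log(1/\eps)$, this proves \eqref{eq:S}. \qed

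\section{Discussion and outlook}
\label{sec:discussion}

\paragraph*{Comparison with the renormalization group.}
The following heuristic plays no part in the proofs. In the continuum, bond disorder is a white-noise mass of variance $\Delta$ for a Dirac fermion. To first order in $\Delta$, it multiplies the Lyapunov exponents by $1+\Delta/2\pi$. The one-loop flow $\dd\Delta/\dd\log\ell=-\Delta^2/\pi$ \cite{DD,LFSG} gives $\Delta\simeq\pi/\log\ell$ on the scale $\ell$, whatever the bare value. At $\ell\sim1/\eps$ this is the bracket in \eqref{eq:S}, including the coefficient $\frac12$. In the exact solution the logarithm arises much as it does in the susceptibility of the Heisenberg chain \cite{YangYang}.

\paragraph*{Scope.}
The solution covers the distributions \eqref{eq:mu} at their self-dual temperature. A change of temperature leaves this family. Our results therefore say nothing about the predicted $\log\log$ divergence of the specific heat.

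\section{Open problems}

\begin{itemize}
\item \emph{Finite-size corrections.} Marginal irrelevance predicts $N/\xi_N\to\pi/4$ at $\theta=\frac12$, and an effective central charge $\frac12$. Theorem~\ref{th:finite} reduces both predictions to finer asymptotics of \eqref{eq:tau}.
\item \emph{Other bond distributions.} We expect the bracket in \eqref{eq:S} to hold at the critical point of every non-degenerate, sufficiently regular distribution of independent ferromagnetic bonds.
\end{itemize}

\end{document}
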